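# Tight Guarantees for Pandora's Box with Correlations

Claude

*Autonomous unpublished manuscript*

## Abstract

In Pandora's Box we pay to inspect boxes with random values, and minimize the inspection cost plus the value we keep. For correlated values, Gergatsouli and Tzamos proved that two variants of Weitzman's rule are within factors 4.428 and 5.828 of the best strategy with a fixed opening order. Bansal, Huang and Zhu later obtained a factor of 4 by LP rounding.

We determine the exact ratio of Weitzman's rule. For both variants it is an explicit constant $\rho\approx4.08$, so the rule is not a 4-approximation. We then give an algorithm of cost at most $(1+\varepsilon)(\sqrt{\mathrm{OPT}_o}+\sqrt{\mathrm{OPT}})^2$, where $\mathrm{OPT}_o$ is the part of the optimum spent on inspection. This improves on $4\,\mathrm{OPT}$ whenever the optimum pays for its value, and it is NP-hard to beat at every ratio $\mathrm{OPT}_o/\mathrm{OPT}$. Finally, we show that approximating the fully-adaptive optimum within any constant is NP-hard, as is approximating Uniform Decision Tree.

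## 1 Introduction

A decision maker can often learn the quality of an option only by paying to examine it. Weitzman [Wei79] modeled this as Pandora's Box. For independent values he showed that an index rule is optimal: compute a *reservation value* for each box, and open the boxes in that order until the best value seen beats the next index.

Chawla et al. [CGT+20] introduced the correlated problem and gave a 9.22-approximation against *partially-adaptive* strategies, which fix their opening order in advance. Gergatsouli and Tzamos [GT23] showed that Weitzman's rule does better if the indices are recomputed after each step. They obtained 4.428 when the rule conditions only on not having stopped, and 5.828 when it conditions on the values seen. Bansal, Huang and Zhu [BHZ25] reached 4 with a different algorithm, matching the hardness of the special case Min Sum Set Cover [FLT04].

Three questions remain. Does Weitzman's rule itself achieve 4? In the hard instances of [FLT04] the optimum pays only opening costs, so must the factor 4 also be paid on the values? And is a constant factor possible against fully-adaptive strategies? We show that all three answers are negative, the last assuming P $\ne$ NP.

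### 1.1 Our Contribution

Write $\mathrm{OPT}=\mathrm{OPT}_o+\mathrm{OPT}_v$ for the opening cost and the value paid by the partially-adaptive benchmark.

- **Exact ratio of Weitzman's rule.** Both variants of [GT23] have worst-case ratio exactly $\rho$, where $4.07<\rho<4.09$ (Theorem 3.1).

- **Going below $4\,\mathrm{OPT}$.** We give a polynomial-time algorithm whose cost, up to a factor $1+\varepsilon$, is at most
$$\big(\sqrt{\mathrm{OPT}_o}+\sqrt{\mathrm{OPT}}\big)^2\ \le\ 4\,\mathrm{OPT}_o+2\,\mathrm{OPT}_v$$
(Theorem 4.1). For example, the ratio is $2.25$ when a quarter of the optimum is opening cost, and it tends to 1 as this share vanishes.

- **Optimality.** This bound is NP-hard to improve for every value of $\mathrm{OPT}_o/\mathrm{OPT}$ (Theorem 4.2). In particular, the coefficient 2 cannot be lowered while keeping the coefficient 4.

- **The benchmark cannot be strengthened.** Against fully-adaptive strategies, every constant factor is NP-hard (Theorem 5.1). The same holds for Uniform Decision Tree (Theorem 5.2). This answers an open question of [LLM20, CGMT23].

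Our analysis of Weitzman's rule replaces the histograms of [FLT04, GT23] by one inequality for each level of the reservation value. That inequality does not depend on how the distribution is updated. The new algorithm rounds an LP as in [BBFT21, BHZ25], and its new ingredient is the stopping rule. The hardness results hide a secret in a constant number of independent samples from a hard coverage instance.

### 1.2 Related Work

The LP relaxation and the scenario-aware benchmark below come from [CGT+20]. Rounding with rates proportional to $1/\tau$ is due to Bansal, Batra, Farhadi and Tetali [BBFT21], and its Poisson form for Pandora's Box is due to [BHZ25]. The guarantee stated in [BHZ25] is $4\,\mathrm{OPT}$. For unit costs, their analysis also gives $4\,\mathrm{OPT}_o+\mathrm{OPT}_v$ for a clairvoyant stopping rule, which sees unopened boxes. Theorem 4.2 shows that no efficient strategy can match that bound.

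Chawla et al. [CGMT23] gave an $O(\log m)$-approximation for the fully-adaptive problem with $m$ scenarios, and showed that constant factors for it and for Uniform Decision Tree are equivalent. For the latter problem, the best hardness factor we know of was $4-\varepsilon$ [CPR+11]. Li, Liang and Mussmann [LLM20] obtained an $O(1/\alpha)$-approximation in time $\exp(\tilde O(m^\alpha))$; see [Szy26] for a recent account. Our reduction is consistent with their algorithm, since its exponent grows with the factor ruled out.

## 2 Preliminaries

There are $n$ boxes, and box $b$ has opening cost $c_b>0$. A *scenario* $s$ is drawn from an explicitly given finite distribution $(p_s)$ and fixes a value $v^s_b\ge0$ in each box. A strategy opens boxes one at a time, and then stops and keeps the smallest value seen. It pays this value plus the costs of the opened boxes. We write $\mathrm{ALG}$ for the expected payment of the algorithm under discussion.

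**Benchmarks.** A *fully-adaptive* strategy may base every decision on the values seen so far. A *partially-adaptive* strategy fixes the order and adapts only its stopping time.

Our upper bounds hold against any fixed order, even with a stopping time that depends on the whole scenario. We call this a *scenario-aware benchmark*. Its expected opening cost and value are $\mathrm{OPT}_o$ and $\mathrm{OPT}_v$. In scenario $s$ it keeps the value $v_s$, found in box $b(s)$. We lay its order out on a time line, where box $b$ occupies an interval $J_b$ of length $c_b$. Our lower bounds use ordinary partially-adaptive strategies as the benchmark.

### 2.1 Weitzman's Algorithm

The following is the rule of [GT23].

> **Algorithm 1: Weitzman's rule.** Let $R$ be the set of all scenarios and let $c'=c$. Repeat:
> 1. For each box $b$, let $\sigma_b$ be the largest solution of $\mathbb E[(\sigma_b-v_b)^+\mid R]=c'_b$.
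> 2. Open a box $b$ with the smallest $\sigma_b$, and stop if $v_b\le\sigma_b$.
> 3. Set $c'_b=0$. Keep in $R$ the scenarios with $v^s_b>\sigma_b$ (**Variant 1**), or those with $v^s_b=v_b$ (**Variant 2**).

## 3 Competing with the Partially-Adaptive

For $g\ge2$, let $y=y_g$ be the function that vanishes on $(-\infty,0)$ and satisfies
$$y(x)=1+\int_{x-g}^x y(u)\,du\qquad(x\ge0).$$
Thus $y(x)=e^x$ on $[0,g]$, and $y'(x)=y(x)-y(x-g)$, where $y'$ is the right derivative. Explicitly, $y(x)=\sum_{0\le k\le x/g}(kg-x)^ke^{x-kg}/k!$. Define
$$I(g)=\int_0^\infty\frac{dx}{y_g(x)},\qquad \rho=\inf_{g\ge2}\frac{g^2}{g-I(g)}.$$

**Theorem 3.1.** *Both variants of Algorithm 1 satisfy $\mathrm{ALG}\le\rho\cdot\mathrm{OPT}$. For every $\varepsilon>0$ there is an instance on which both variants pay more than $\rho-\varepsilon$ times the partially-adaptive optimum.*

We prove the two statements in Sections 3.1 and 3.2. The following estimates are proved in Appendix A.1.

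**Lemma 3.2.** *For $g\ge2$ and $x\ge0$ we have $\frac34y(x)<y'(x)\le y(x)$. Hence $e^{3x/4}\le y(x)\le e^x$ and $1\le I(g)\le\frac43$. Moreover, $4.07<\rho<4.09$.*

### 3.1 Upper Bound for Both Variants

View the runs of Algorithm 1 as a tree. At node $u$, let $R_u$ be the current set of scenarios, $\sigma_u$ the smallest reservation value, and $A_u\subseteq R_u$ the nonempty set of scenarios that stop there. The sets at the children of $u$ partition $R_u\setminus A_u$. This is all we use about the update.

If $b$ is opened at $u$, the definition of $\sigma_u$ gives
$$c'_b\Pr[R_u]+\sum_{s\in A_u}p_sv^s_b=\sigma_u\Pr[A_u].$$
Let $\sigma_s=\sigma_u$ for $s\in A_u$. Summing over the nodes, as in [GT23], gives
$$\mathrm{ALG}\le\mathbb E[\sigma_s].\tag{1}$$
Since $\sigma_u$ is the smallest reservation value and $c'\le c$, we also have
$$\mathbb E[(z-v_b)^+\mid R_u]\le c_b\qquad\text{for every box } b \text{ and every } z\le\sigma_u.\tag{2}$$

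We will combine the inequalities (2) with weights given by a function $\Phi$. Fix $g\ge2$. Set $\Phi(1/y(x))=y(x)/y'(x)$ for $x\ge0$, and $\Phi(t)=0$ for $t>1$. Let
$$h(t,v)=\big(1-\Phi(t)(1-v)^+\big)^+.$$

**Lemma 3.3.** *We have $\int_0^\infty\Phi(t)\,dt=I(g)$. For all $t>0$ and $v\ge0$,*
$$\int_0^\infty h(t/z,\,v/z)\,dz=t+gv.$$

*Proof.* The first identity follows by substituting $t=1/y(x)$.

In the second, the range $z<t$ contributes $t$. On the remaining range, substitute $z=t\,y(x)$. Put $r=v/t$ and $f(x)=\min\{y(x),r\}$. Then $h\,dz$ equals $t\,dx$ times
$$\big(y'(x)-(y(x)-r)^+\big)^+=\big(f(x)-y(x-g)\big)^+=f(x)-f(x-g).$$
The last step holds because $y$ is nondecreasing. Finally, $\int_0^X(f(x)-f(x-g))\,dx=\int_{X-g}^Xf$, which tends to $gr$ as $X\to\infty$. ∎

*Proof of the upper bound in Theorem 3.1.* Given the scenario $s$, draw $t_s$ uniformly from $J_{b(s)}$. Then $\mathbb E[t_s]\le\mathrm{OPT}_o$.

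Fix $z>0$ and a node $u$ with $\sigma_u\ge z$. Multiply (2) by $\frac1{zc_b}\int_{J_b}\Phi(gt/z)\,dt$ and sum over $b$. On the left, keep only the term $b=b(s)$ for each scenario. Since the intervals $J_b$ are disjoint,
$$\mathbb E\big[\Phi(gt_s/z)\,(1-v_s/z)^+\,\big|\,R_u\big]\le\frac1z\int_0^\infty\Phi(gt/z)\,dt=\frac{I(g)}g.$$
It follows that
$$\mathbb E[h(gt_s/z,\,v_s/z)\mid R_u]\ge1-I(g)/g.$$

Consider the nodes $u$ that have $\sigma_u\ge z$ and no ancestor with this property. Their sets $R_u$ are disjoint, and together they contain every scenario with $\sigma_s\ge z$. Summing over these nodes and using $h\ge0$,
$$\big(1-I(g)/g\big)\Pr[\sigma_s\ge z]\le\mathbb E[h(gt_s/z,\,v_s/z)].$$
Now integrate over $z$. By (1) and Lemma 3.3,
$$\big(1-I(g)/g\big)\,\mathrm{ALG}\le\mathbb E[gt_s+gv_s]\le g\cdot\mathrm{OPT}.$$
Taking the infimum over $g$ completes the proof. ∎

### 3.2 Lower Bound

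The tight instance repeats one pattern of times and values at many scales. The next lemma provides the pattern, and is proved in Appendix A.1.

**Lemma 3.4.** *There are $g\ge2$ and a random pair $(\tau,\nu)\in(0,1]\times[0,1)$ such that $\mathbb E[\tau+\nu]=(g-I(g))/g^2$ and*
$$\mathbb E\big[\mathbf 1\{\tau\le t\}\,(\tau-t\nu)^+\big]\le t^2\qquad\text{for all }t>0.\tag{3}$$

*Proof of the lower bound in Theorem 3.1.* Fix $\delta\in(0,1)$ and an integer $N\ge1$. Put $q=1+\delta$, $M=q^N$ and $H=2M$. Draw $(\tau,\nu)$ from Lemma 3.4. Independently, draw $X\ge1$ with $\Pr[X\ge x]=1/x$, and let $\ell=\min\{N,\lfloor\log_qX\rfloor\}$. There are two kinds of boxes.

- For $0\le i\le N$, box $P_i$ costs $q^{i-1}\Pr[\ell=i\mid\ell\ge i]$. Its value is $0$ if $\ell=i$, and $H$ otherwise.
- For $1\le j\le\lceil M/\delta\rceil$, box $Q_j$ costs $\delta$. Its value is $\delta\lceil X\nu/\delta\rceil$ if $X<M$ and $X\tau\in K_j:=((j-1)\delta,j\delta]$. Otherwise its value is $H$.

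Only finitely many value vectors occur.

**The algorithm.** We claim that both variants open $P_0,P_1,\dots$ until they find a zero. Suppose $P_0,\dots,P_{i-1}$ have been opened and all showed $H$. In both variants, $R=\{X\ge z\}$ with $z=q^i$.

Box $P_i$ has reservation value $q^{i-1}<z$. The earlier boxes $P_{i'}$ have reservation value $H$, and the later ones have at least $z$. For $Q_j$, note that $X/z$ conditioned on $R$ has the law of $X$. Given $\tau$, the product $X\tau$ has density $\tau/t^2$ on $t\ge\tau$. By (3),
$$\mathbb E[(z-v_{Q_j})^+\mid R]\le z\,\mathbb E\big[(1-X\nu)^+\mathbf 1\{X\tau\in K_j/z\}\big]=z\int_{K_j/z}\mathbb E\big[\mathbf 1\{\tau\le t\}(\tau-t\nu)^+\big]\frac{dt}{t^2}\le\delta.$$
So $Q_j$ has reservation value at least $z$, and the claim follows. Here (1) is an equality, so
$$\mathrm{ALG}=\mathbb E[q^{\ell-1}]\ge\frac{\mathbb E[\min\{X,M\}]}{q^2}\ge\frac{\ln M}{q^2}.$$

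**The benchmark.** Open $Q_1,Q_2,\dots$ and then $P_N$, stopping at the first value below $H$. This strategy is partially-adaptive. It pays at most $X(\tau+\nu)+2\delta$ if $X<M$, and at most $3M$ otherwise. Since $\mathbb E[X\mathbf 1\{X<M\}]=\ln M$,
$$\mathrm{OPT}\le\mathbb E[\tau+\nu]\ln M+5.$$
Letting $N\to\infty$ and then $\delta\to0$, our lower bound on the ratio tends to $g^2/(g-I(g))\ge\rho$. ∎

## 4 The Optimal Trade-off Between Opening Cost and Value

By Theorem 3.1, Weitzman's rule cannot reach the factor 4, so we turn to a different algorithm.

**Theorem 4.1.** *Let $\kappa\in(0,1]$, $\beta=1+\kappa$ and $\varepsilon>0$. In time polynomial in the input size and $1/\varepsilon$, Algorithm 2 outputs a random partially-adaptive strategy such that, against every scenario-aware benchmark,*
$$\mathrm{ALG}\le(1+\varepsilon)\,\frac{\beta^2}{\kappa}\,\mathrm{OPT}_o+\beta\,\mathrm{OPT}_v.\tag{4}$$
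*A value of $\kappa$ can be found in polynomial time for which*
$$\mathrm{ALG}\le(1+\varepsilon)^2\big(\sqrt{\mathrm{OPT}_o}+\sqrt{\mathrm{OPT}}\big)^2.$$
*If the costs are polynomially bounded integers, (4) holds with $\varepsilon=0$.*

### 4.1 Delayed Stopping

Let $t_j=(1+\varepsilon)^{j-1}\min_bc_b$, for $j$ up to the first index with $t_j\ge\sum_bc_b$. For polynomially bounded integer costs, use $t_j=j$ instead. Consider the linear program
$$\begin{aligned}\mathrm{LP}_\kappa=\min\ &\sum_sp_s\sum_{b,j}z^s_{bj}\,(\beta t_j+\kappa v^s_b)\\ \text{s.t. }&\sum_b\sum_{j'\le j}c_b\,x_{bj'}\le t_j&&\text{for all }j,\\&\sum_{b,j}z^s_{bj}=1,\quad 0\le z^s_{bj}\le x_{bj}&&\text{for all }s,b,j.\end{aligned}$$
A benchmark gives a feasible solution. Round the right endpoint of $J_b$ up to a grid point $t_j$, set $x_{bj}=1$, and let $z^s$ select $b(s)$. Therefore
$$\mathrm{LP}_\kappa\le(1+\varepsilon)\beta\,\mathrm{OPT}_o+\kappa\,\mathrm{OPT}_v.\tag{5}$$

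> **Algorithm 2: Delayed stopping.**
> 1. Solve the LP. Draw independent times $\alpha_b\in(0,\infty]$, where $\alpha_b$ has hazard rate $r_b(\tau)=\frac\beta\tau\sum_{j:\,\beta t_j\le\tau}x_{bj}$.
> 2. Open the boxes with finite $\alpha_b$ in increasing order of $\alpha_b$.
> 3. Before opening $b$, stop if some opened box $b'$ has $\alpha_{b'}+\kappa v_{b'}\le\alpha_b$.

In words, each opened box sets a deadline, delayed in proportion to its value, and the search ends at the earliest deadline.

*Proof of Theorem 4.1.* Fix a scenario and drop it from the notation. Let $D=\min_b(\alpha_b+\kappa v_b)$, and let $W$ be the box attaining the minimum. Ties have probability zero. Let $D_{-b}$ be the same minimum over the boxes other than $b$, and put $G(u)=\Pr[D>u]$.

Since $\sum_{b,j} x_{bj}\ge1$, we have $G(u)=O(u^{-\beta})$, so $\mathbb E[D]$ is finite. Box $b$ is opened exactly when $\alpha_b<D_{-b}$. In particular, $W$ is opened.

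**Bounding the opening cost.** By independence,
$$\Pr[b\text{ is opened}]=\int_0^\infty r_b(\tau)\Pr[\alpha_b>\tau]\Pr[D_{-b}>\tau]\,d\tau\le\int_0^\infty r_b(\tau)\,G(\tau)\,d\tau.$$
The first LP constraint gives $\sum_bc_br_b(\tau)\le1$. So the expected opening cost is at most $\int G=\mathbb E[D]$.

**Bounding the value.** The value kept is at most $v_W=(D-\alpha_W)/\kappa$. By independence, $\Pr[\alpha_b>\tau]\Pr[D_{-b}>\tau+\kappa v_b]=G(\tau+\kappa v_b)$. Hence
$$\begin{aligned}\mathbb E[\alpha_W]&=\sum_b\int_0^\infty\tau\,r_b(\tau)\,G(\tau+\kappa v_b)\,d\tau=\beta\sum_{b,j}x_{bj}\int_{\beta t_j+\kappa v_b}^\infty G(u)\,du\\&\ge\beta\Big(\mathbb E[D]-\sum_{b,j}z_{bj}(\beta t_j+\kappa v_b)\Big).\end{aligned}$$
The inequality uses $x\ge z$, $G\le1$ and $\sum z_{bj}=1$.

When we add the two bounds, $\mathbb E[D]$ cancels. The expected cost in this scenario is at most
$$\frac\beta\kappa\,\mathbb E[D]-\frac1\kappa\,\mathbb E[\alpha_W]\le\frac\beta\kappa\sum_{b,j}z_{bj}(\beta t_j+\kappa v_b).$$
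Thus $\mathrm{ALG}\le\frac\beta\kappa\mathrm{LP}_\kappa$, and (5) gives (4).

**Choosing $\kappa$.** Among the multiples of $1/\lceil1/\varepsilon\rceil$ in $(0,1]$, pick the $\kappa$ that minimizes $\frac\beta\kappa\mathrm{LP}_\kappa$. We have
$$\frac{\beta^2}\kappa\mathrm{OPT}_o+\beta\,\mathrm{OPT}_v=\mathrm{OPT}_o+\mathrm{OPT}+\kappa\,\mathrm{OPT}+\frac{\mathrm{OPT}_o}\kappa.$$
At $\kappa=\sqrt{\mathrm{OPT}_o/\mathrm{OPT}}$ this equals $(\sqrt{\mathrm{OPT}_o}+\sqrt{\mathrm{OPT}})^2$. Rounding $\kappa$ up to the grid adds at most $\varepsilon\,\mathrm{OPT}$. ∎

### 4.2 Lower Bound

**Theorem 4.2.** *For every rational $\kappa\in(0,1)$ and every $\varepsilon>0$, there is $L>0$ such that it is NP-hard to distinguish the following cases.*

- *Yes: some partially-adaptive strategy has expected opening cost at most $(\kappa^2+\varepsilon)L$ and expected value at most $(1-\kappa^2+\varepsilon)L$.*
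- *No: every strategy, even a fully-adaptive one, has expected cost at least $((1+\kappa)^2-\varepsilon)L$.*

In the Yes case, the bound of Theorem 4.1 tends to $(1+\kappa)^2L$ as $\varepsilon\to0$, so that bound is tight. Likewise, a guarantee $a\,\mathrm{OPT}_o+b\,\mathrm{OPT}_v$ requires $a\kappa^2+b(1-\kappa^2)\ge(1+\kappa)^2$. For $1<b<2$, taking $\kappa\to b-1$ gives $a\ge b^2/(b-1)$, which matches (4). These conclusions assume P $\ne$ NP, or RP $\ne$ NP for randomized algorithms.

We reduce from the following problem.

**Theorem 4.3** ([FLT04], building on [Fei98]). *Fix $C,\eta'>0$. Given a family $\mathcal F$ of subsets of a set $U$ and an integer $k$, it is NP-hard to distinguish the following cases.*

- *Yes: some $k$ sets cover $U$.*
- *No: for every $\ell\le Ck$, any $\ell$ sets leave at least an $e^{-\ell/k}-\eta'$ fraction of $U$ uncovered.*

The original statement has $(1-1/k)^\ell$ in place of $e^{-\ell/k}$. Instances with bounded $k$ can be solved by enumeration, so we may take $k$ large and absorb the difference into $\eta'$.

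Our instance needs information that is cheap in the Yes case and out of reach in the No case. Draw $e_1,\dots,e_d$ independently and uniformly from $U$. A *probe* of a set $S\in\mathcal F$ reveals all pairs $(i,e_i)$ with $e_i\in S$, and we say that it *finds* these elements.

**Lemma 4.4.** *Suppose any $K$ sets leave at least a $\delta$ fraction of $U$ uncovered. Then an adaptive procedure making at most $K$ probes finds all of $e_1,\dots,e_d$ with probability at most $(1-\delta)^d$.*

*Proof.* At any point, let $u\ge\delta$ be the uncovered fraction and $r$ the number of elements not yet found. Given the history, these elements are independent and uniform on the uncovered part. If the next probe lowers $u$ to $u'$, each of them stays unfound with probability $u'/u$. Writing $r'$ for the new count,
$$\mathbb E\big[(1-\delta/u')^{r'}\big]=\Big(1-\frac{u'}u+\frac{u'}u\Big(1-\frac\delta{u'}\Big)\Big)^r=(1-\delta/u)^r.$$
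So $(1-\delta/u)^r$ is a nonnegative martingale, with the convention $0^0=1$. It starts at $(1-\delta)^d$ and equals 1 when $r=0$. ∎

We combine this with additive secret sharing. As in [CGMT23], the information is encoded in the digits of large values. Consider a *base instance* in which each scenario carries a secret $\theta\in\mathbb Z_M$. A *base strategy* is a strategy for that instance which may also give up at any time and take the value $H$.

**Lemma 4.5.** *Fix positive constants $M,H,B,\eta$. Take an instance of Theorem 4.3 with $C$ large enough and $\eta'$ small enough. In polynomial time we can extend a base instance by "signal" boxes, with values in $[H,H+\eta]$, so that the following hold.*

- *In the Yes case, $k$ fixed signal boxes of total cost $\eta$ reveal $\theta$.*
- *In the No case, every strategy has expected cost at least $\min\mathbb E[\min\{\mathrm{cost},B\}]-\eta$, where the outer minimum is over base strategies.*

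*Proof.* Let $C_0=\lceil B/\eta\rceil$ and $\delta=e^{-C_0}/2$. Require $C\ge C_0$ and $\eta'\le\delta$, and choose a constant $d$ with $B(1-\delta)^d\le\eta$.

Extend each scenario by independent uniform elements $e_1,\dots,e_d\in U$, and by shares $\zeta_1,\dots,\zeta_d\in\mathbb Z_M$ that are uniform subject to $\sum_i\zeta_i=\theta$. The number of scenarios grows by a factor of at most $(M|U|)^d$. For each $S\in\mathcal F$, add a box of cost $\eta/k$ whose value in $[H,H+\eta]$ encodes the list $\{(i,e_i,\zeta_i):e_i\in S\}$. In the Yes case, the boxes of a cover reveal all the shares.

In the No case, fix a deterministic strategy. Cut its run off once it has opened $C_0k$ signal boxes. By then it has paid at least $B$, so $\min\{\mathrm{cost},B\}$ is determined by the shortened run.

Compare this with a *null* experiment in which the shares are uniform and independent of everything else. Any proper subset of the shares has the same law in both experiments, given the base scenario and the $e_i$. So each run that leaves some $e_i$ unfound has the same probability in both. By Lemma 4.4, applied in the null experiment, the other runs have total probability at most $(1-\delta)^d$. Hence the two expectations of $\min\{\mathrm{cost},B\}$ differ by at most $\eta$.

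In the null experiment, a base strategy can simulate the signal boxes with its own coins. It gives up if the run is cut off or keeps a signal value. This does not increase $\min\{\mathrm{cost},B\}$. ∎

*Proof of Theorem 4.2.* Set
$$\beta=1+\kappa,\qquad H=\frac\beta\kappa,\qquad\Lambda=\frac1{\kappa^2(1-\kappa)},\qquad B=\kappa\beta^2\Lambda+H.$$
Let $N$ be a large constant and $t_i=i/N$. The base instance is as follows.

- For $i\in[N]$ and $e\in U$, there is a scenario $(i,e)$ of weight $t_i^{-\beta}/(N|U|)$ with secret $0$.
- There is one scenario $\bot$ of weight $1/\kappa$ with secret $1$.
- For $i\in[N]$ and $S\in\mathcal F$, there is a box $(i,S)$ of cost $1/(Nk)$. Its value is $0$ in the scenarios $(i,e)$ with $e\in S$, and $H$ in all others.

Let $Z$ be the total weight, which depends only on $N$ and $\kappa$. Probabilities are weights divided by $Z$; the constants $t_i^{-\beta}$ can be rounded to rationals with arbitrarily small effect. Add signal boxes using Lemma 4.5, and put $L=\Lambda/Z$.

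In the Yes case, first open the $k$ signal boxes, and stop if the secret is 1. Otherwise open the boxes $(i,S)$, for $S$ in the cover and in increasing order of $i$, until a zero appears. This strategy is partially-adaptive. Its expected opening cost is at most
$$\eta+\frac1Z\sum_i\frac{t_i^{-\kappa}}N\le\eta+\frac1{Z(1-\kappa)}=\eta+\kappa^2L.$$
Its expected value is at most $(H+\eta)/(\kappa Z)\le(1-\kappa^2)L+\eta$.

For the No case we use the following lemma, proved in Appendix A.2.

**Lemma 4.6.** *Let $N$ be large enough, and then let $C$ be large enough and $\eta'$ small enough. In the No case, every base strategy has $\mathbb E[\min\{\mathrm{cost},B\}]\ge(\beta^2-\varepsilon/2)L$.*

Choose $N$ first, then a rational $\eta\le\varepsilon L/2$, and finally $C$ and $\eta'$. Lemmas 4.5 and 4.6 now give the theorem. ∎

## 5 Competing with the Fully-Adaptive

A fully-adaptive optimum can use the secret to choose its next box, and this makes the gap unbounded.

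**Theorem 5.1.** *It is NP-hard to approximate the fully-adaptive optimum of Pandora's Box within any constant factor.*

*Proof.* The base instance has a uniform secret $\theta\in\mathbb Z_M$ and $M$ boxes of cost 1. Box $\theta$ has value $0$, and the others have value $H=M$. Apply Lemma 4.5 with $B=2M$ and $\eta=1/2$.

In the Yes case, we learn $\theta$ and open box $\theta$, paying $3/2$. A deterministic base strategy tries boxes in a fixed order until it finds the zero or takes the value $M$. It therefore has $\mathbb E[\min\{\mathrm{cost},B\}]\ge(M+1)/2$. So in the No case every strategy pays at least $M/2$. The gap is $M/3$, and $M$ is an arbitrary constant. ∎

In Uniform Decision Tree, a hypothesis is drawn uniformly from a given list. We must identify it with as few of the given tests as possible, in expectation. Hardness transfers to this problem through [CGMT23]. The direct proof below needs only binary tests.

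**Theorem 5.2.** *It is NP-hard to approximate Uniform Decision Tree within any constant factor, even when every test has two outcomes.*

*Proof.* Fix an integer $A\ge1$, and apply Theorem 4.3 with $C=2A$ and $\eta'=e^{-2A}/2$. We may assume that every element lies in some set. Put $\delta=e^{-2A}/4$, $d=\lceil2/\delta\rceil$ and $q=d^2|U|$. Let $(U',\mathcal F')$ consist of $q$ disjoint copies of $(U,\mathcal F)$.

The hypotheses are the tuples $(e_1,\dots,e_d)\in(U')^d$. For each $S\in\mathcal F'$ there is a test "is some $e_i$ in $S$?". For each $i$ and $u\in U'$ there is a test "is $e_i=u$?".

In the Yes case, $kq$ tests of the first kind reveal which copies contain some $e_i$. There are at most $d$ such copies, so at most $d^2|U|=q$ tests of the second kind finish the identification. The total is at most $2kq$.

In the No case, any $Akq$ sets include at most $2Ak$ sets from each of at least half of the copies. They therefore leave at least a $\delta$ fraction of $U'$ uncovered, which is at least two elements. Every test can be answered with one probe. By Lemma 4.4, with probability at least $1/2$ some $e_i$ is still unfound after up to $Akq$ tests. Replacing it by another uncovered element gives a second consistent hypothesis. So the expected number of tests is at least $Akq/2$, and the gap is $A/4$. ∎

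How the best fully-adaptive ratio grows with the number of scenarios $m$ remains open. It is unbounded by Theorem 5.1, and $O(\log m)$ by [CGMT23].

## References

- [BBFT21] N. Bansal, J. Batra, M. Farhadi, P. Tetali. Improved approximations for min sum vertex cover and generalized min sum set cover. SODA 2021.
- [BHZ25] N. Bansal, Z. Huang, Z. Zhu. Optimal 4-approximation for the correlated Pandora's problem. arXiv:2509.17029, 2025.
- [CGMT23] S. Chawla, E. Gergatsouli, J. McMahan, C. Tzamos. Approximating Pandora's box with correlations. APPROX 2023. arXiv:2108.12976.
- [CGT+20] S. Chawla, E. Gergatsouli, Y. Teng, C. Tzamos, R. Zhang. Pandora's box with correlations: learning and approximation. FOCS 2020.
- [CPR+11] V. Chakaravarthy, V. Pandit, S. Roy, P. Awasthi, M. Mohania. Decision trees for entity identification: approximation algorithms and hardness results. ACM Transactions on Algorithms 7(2), 2011.
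- [Fei98] U. Feige. A threshold of ln n for approximating set cover. Journal of the ACM 45(4), 1998.
- [FLT04] U. Feige, L. Lovász, P. Tetali. Approximating min sum set cover. Algorithmica 40(4), 2004.
- [GT23] E. Gergatsouli, C. Tzamos. Weitzman's rule for Pandora's box with correlations. NeurIPS 2023. arXiv:2301.13534.
- [LLM20] R. Li, P. Liang, S. Mussmann. A tight analysis of greedy yields subexponential time approximation for uniform decision tree. SODA 2020.
- [Szy26] M. Szyfelbein. Simpler logarithmic approximation algorithms for the optimal decision tree and adaptive set cover. arXiv:2604.12036, 2026.
- [Wei79] M. Weitzman. Optimal search for the best alternative. Econometrica 47(3), 1979.

## A Appendix

### A.1 Proofs from Section 3

*Proof of Lemma 3.2.* Suppose $0<\lambda<1$ and $e^{-\lambda g}<1-\lambda$. We claim that $y'>\lambda y$ on $[0,\infty)$. This is clear on $[0,g)$, and $y'$ is continuous on $[g,\infty)$. At a first point $x\ge g$ where the claim failed, we would have $y(x-g)\le e^{-\lambda g}y(x)$. Then $y'(x)\ge(1-e^{-\lambda g})y(x)>\lambda y(x)$, a contradiction.

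The choice $\lambda=3/4$ is valid for all $g\ge2$. In particular $y\ge0$, so $y'\le y$. The bounds on $y$ and $I(g)$ follow.

**Upper bound on $\rho$.** Put $\omega=e^{-g}$. For $0\le u\le g$ we have $y(g+u)=e^{g+u}(1-\omega u)$. Use $\frac1{1-\omega u}\le1+\frac{\omega u}{1-\omega g}$ on this range, and $y'\ge\lambda y$ beyond $2g$. This gives
$$I(g)\le(1-\omega)+\omega(1-\omega)+\frac{\omega^2(1-\omega-\omega g)}{1-\omega g}+\frac{\omega^2}{\lambda(1-\omega g)}=1+\frac{\omega^2(1/\lambda-\omega)}{1-\omega g}.$$
Take $g=2.15$ and $\lambda=0.83$, which is valid because $e^{-\lambda g}<0.168$. Then $I(g)<1.01975$, so $\rho<4.6225/1.13025<4.09$.

**Lower bound on $\rho$.** For $x\ge g$ we have $y(x-g)\ge\omega y(x)$, so $y'\le(1-\omega)y$. Hence $I(g)\ge1+\omega^2/(1-\omega)$. The right side is convex in $g$, and its tangent at $g=2.1$ gives $I(g)\ge1.0938-0.0366\,g$. Therefore
$$\frac{g^2}{g-I(g)}\ge\frac{g^2}{1.0366\,g-1.0938}\ge\frac{4\cdot1.0938}{1.0366^2}>4.07.\qquad∎$$

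*Proof of Lemma 3.4.* Let $dy$ be the Stieltjes measure of $y$. It consists of a unit atom at 0 and the density $y'$ on $(0,\infty)$, and it satisfies $dy=\delta_0+\mathbf 1_{[0,g]}*dy$. For $x\ge0$ define
$$a(x)=\int_{[0,\infty)}y(x+u)^{-2}\,dy(u).$$
By Lemma 3.2, $a$ is continuous and $0<a(x)\le3e^{-3x/2}$. The equation for $dy$ gives
$$a(x)=y(x)^{-2}+\int_x^{x+g}a(u)\,du.$$

**An identity.** Let
$$F(x)=\int_x^\infty\big(y(x)-y(u-g)\big)^+a(u)\,du=\int_x^{x+g}\big(y(x)-y(u-g)\big)\,a(u)\,du.$$
The function $F$ is locally Lipschitz, and almost everywhere
$$F'(x)=y'(x)\Big(\int_x^{x+g}a(u)\,du-a(x)\Big)=-\frac{y'(x)}{y(x)^2}.$$
Both $F$ and $1/y$ vanish at infinity. Hence
$$F(x)=1/y(x).\tag{6}$$

**Three integrals.** Let $Y=y*dy$. By Fubini's theorem, with all integrals over $[0,\infty)$,
$$\int a=I(g),\qquad m_0:=\int y\,a=\int\frac{Y(w)}{y(w)^2}\,dw,\qquad m_1:=\int y(x-g)\,a(x)\,dx=\int\frac{Y(w-g)}{y(w)^2}\,dw.$$
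For $p>1$, the Laplace transforms are $\hat y(p)=1/(p-1+e^{-gp})$ and $\hat Y=p\hat y^2$. Thus $(1-ge^{-gp})\hat Y=-p\,\frac{d\hat y}{dp}$. Inverting, $Y(w)-gY(w-g)=y(w)+wy'(w)$ almost everywhere. Divide by $y(w)^2$ and integrate by parts to obtain
$$m_0-g\,m_1=2I(g).\tag{7}$$

**Choosing $g$.** By (7), $m_0\ge2$. Since $Y(w)\le(1+w)e^w$, we also have $m_0\le\int(1+w)e^{-w/2}\,dw=6$. The same bound and dominated convergence show that $m_0$ is continuous in $g$. So there is $g\in[2,6]$ with $m_0=g$. Fix this $g$.

Draw $\xi\ge0$ with density $y\,a/g$, and set
$$\tau=\frac1{g\,y(\xi)},\qquad\nu=\frac{y(\xi-g)}{y(\xi)}.$$
Then $\mathbb E[\tau]=I(g)/g^2$. By (7), $\mathbb E[\nu]=m_1/g=(g-2I(g))/g^2$. Their sum is $(g-I(g))/g^2$.

It remains to check (3). For $t\le1/g$, write $t=1/(g\,y(x))$. The left side of (3) is then $F(x)/(g^2y(x))$, which equals $t^2$ by (6). For $t\ge1/g$ the left side is nonincreasing in $t$, so (3) continues to hold. ∎

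### A.2 Proofs from Section 4

*Proof of Lemma 4.6.* We work with weights, that is, we multiply all expectations by $Z$. The goal is a lower bound of $\beta^2\Lambda$ up to an arbitrarily small error. Put $B_0=B-H=\kappa\beta^2\Lambda$.

It suffices to consider deterministic base strategies that stop on finding a zero. Such a strategy sees only the value $H$ until then. So it opens a fixed sequence of boxes, of total cost $\tau_0$ say, and afterwards takes the value $H$.

If $\tau_0>B_0$, scenario $\bot$ alone contributes at least $B_0/\kappa=\beta^2\Lambda$. So assume $\tau_0\le B_0$, in which case the cost never exceeds $B$. Let $W(\tau)$ be the weight of the scenarios in which no box completed by time $\tau$ contains a zero. The weighted cost is
$$\int_0^{\tau_0}W(\tau)\,d\tau+H\,W(\tau_0).\tag{8}$$

**Bounding $W$.** Consider any collection of boxes of total cost at most $\tau\le B_0$. Suppose it contains $x_ik$ boxes of the form $(i,S)$, so that $\frac1N\sum_ix_i\le\tau$. Take $C\ge NB_0$. In the No case, the weight that this collection leaves without a zero is at least
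$$\frac1\kappa+\frac1N\sum_it_i^{-\beta}e^{-x_i}-Z\eta'.$$
For $\mu>0$ define
$$\psi_\mu(t)=\min_{x\ge0}\big(t^{-\beta}e^{-x}+\mu x\big)=\begin{cases}t^{-\beta}&\text{if }t^{-\beta}\le\mu,\\ \mu\big(1+\ln(t^{-\beta}/\mu)\big)&\text{otherwise.}\end{cases}$$
This function is nonincreasing in $t$, nondecreasing in $\mu$, and integrable on $(0,1)$. So the weight above is at least
$$\frac1\kappa+\int_0^1\psi_\mu-\mu\tau-\Big(\int_0^{1/N}\psi_\mu+Z\eta'\Big).$$
Choose $\mu=(\beta/\tau)^\beta$ for $\tau\le\beta$, and $\mu=e^{\beta-\tau}$ for $\tau\ge\beta$. By direct integration, the first three terms sum to
$$R(\tau)=\begin{cases}\frac\beta\kappa\,(\beta/\tau)^\kappa&\text{if }\tau\le\beta,\\[2pt] \frac1\kappa+e^{\beta-\tau}&\text{if }\tau\ge\beta.\end{cases}$$

Fix a small $\tau_1>0$. On $[\tau_1,B_0]$ the multiplier $\mu$ is bounded. So for any $\gamma>0$, choosing $N$ large and then $\eta'$ small makes the term in parentheses at most $\gamma$ on this range. We conclude that
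$$W(\tau)\ge R(\max\{\tau,\tau_1\})-\gamma\qquad\text{for all }\tau\le\tau_0.$$

**Optimizing the stopping time.** Let $f(\tau)=\int_0^\tau R+H\,R(\tau)$. For $\tau<\beta$ we have $f'(\tau)=R(\tau)(1-\beta/\tau)<0$. For $\tau>\beta$ we have $f'(\tau)=(1-e^{\beta-\tau})/\kappa>0$. So the minimum of $f$ is
$$f(\beta)=\frac{\beta^2}{\kappa(1-\kappa)}+\frac{\beta^2}{\kappa^2}=\beta^2\Lambda.$$

If $\tau_0\ge\tau_1$, then (8) is at least $\beta^2\Lambda-\int_0^{\tau_1}R-B\gamma$. If $\tau_0<\tau_1$, then (8) is at least $H(R(\tau_1)-\gamma)$. As $\tau_1\to0$, we have $\int_0^{\tau_1}R\to0$ and $R(\tau_1)\to\infty$. Choosing $\tau_1$ and $\gamma$ small therefore makes (8) at least $(\beta^2-\varepsilon/2)\Lambda$ in both cases. Dividing by $Z$ proves the lemma. ∎
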